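\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\St}{\mathrm{Stab}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title[A uniform exponent for Schottky subgroups]{A uniform exponent for Schottky subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For each surface of finite type we find an integer $n$ such that, inside the group generated by the $n$-th powers of all mapping classes, every finitely generated all-pseudo-Anosov subgroup is free and convex cocompact. More generally, every finitely generated subgroup of this power subgroup which contains a pseudo-Anosov splits over a subgroup fixing a curve.
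\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a connected oriented surface of genus $g$ with $p$ punctures, where $3g+p-3\ge 2$. Mapping classes are easier to combine after raising them to large powers, and one would like to know when ``large'' depends on $S$ alone. A subgroup of $\Mod(S)$ is \emph{all-pseudo-Anosov} if its nontrivial elements are pseudo-Anosov. A finitely generated subgroup is \emph{convex cocompact} if its orbit maps to the curve graph are quasi-isometric embeddings \cite{FM,Ha,KL1}, and \emph{Schottky} if it is also free.

Fujiwara showed that uniform powers of two independent pseudo-Anosovs generate a Schottky group \cite{Fu}. In her construction of short pseudo-Anosov words, Mangahas showed that uniform powers of two sufficiently different reducible classes generate a free group whose finitely generated all-pseudo-Anosov subgroups are Schottky \cite{Ma}. She asked what remains true for more than two elements, with an exponent independent of the tuple. We prove that one exponent gives the Schottky conclusion for all mapping classes at once. Write $\Mod(S)^n$ for the subgroup generated by all $n$-th powers.

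\begin{thm}\label{schottky}
There is a positive integer $n=n(S)$ such that every finitely generated all-pseudo-Anosov subgroup of $\Mod(S)^n$ is free and convex cocompact.
\end{thm}

This comes from a splitting theorem, which also covers subgroups containing reducible elements.

\medskip
\noindent\textbf{Theorem~\ref{main}.} (Main Theorem) \emph{There is a positive integer $n=n(S)$ with the following property. If $H<\Mod(S)^n$ is finitely generated and contains a pseudo-Anosov, then $H$ acts on a simplicial tree without a global fixed point, so that every edge stabilizer fixes a curve on $S$. If $H$ is all-pseudo-Anosov, then it is Schottky.}
\medskip

For tuples, Theorem~\ref{schottky} reads as follows. There is no hypothesis on the number of elements, their supports, or their relative position.

\begin{cor}
For any $f_1,\dots,f_k\in\Mod(S)$, every finitely generated all-pseudo-Anosov subgroup of $\langle f_1^n,\dots,f_k^n\rangle$, or of its normal closure, is Schottky.
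\end{cor}

The closest earlier results for tuples go through right-angled Artin groups. Large powers of suitable mapping classes generate such a group \cite{Ko,CLM,Ru}, and its convex cocompact subgroups are described in \cite{MT,KMT}. There the exponent depends on the tuple. Normal closures of large powers have been studied for a pseudo-Anosov \cite{DGO}, for classes with large support \cite{CMM}, and for Dehn twists \cite{Da,DHS}. Coulon constructed quotients of $\Mod(S)$ with all-pseudo-Anosov kernel, in which every element has bounded order or is the image of a reducible class \cite{Co1,Co2}.

Two questions going back to Farb and Mosher \cite{FM} ask whether a finitely generated all-pseudo-Anosov group must be convex cocompact, and whether it must be free. Theorem~\ref{schottky} answers both affirmatively in a normal subgroup whose quotient has finite exponent. One cannot replace finite exponent by finite index, because Kent and Leininger found all-pseudo-Anosov closed surface groups when $S$ is closed of genus at least four \cite{KL2}. Their groups therefore have infinite image in $\Mod(S)/\Mod(S)^n$, the quotient considered in \cite[Section 13]{Iv2}.

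The proof builds a quotient of finite exponent by killing subgroups supported on larger and larger subsurfaces. This order of operations, and the practice of lifting polygons by bending them, come from \cite{DHS,BHMS}; see also \cite{CM}. The construction in \cite{BHMS} assumes residual finiteness of certain hyperbolic groups. We use Burnside quotients instead, built by the method of Delzant--Gromov and Coulon \cite{DG,Co1}, and we treat one color of a Bestvina--Bromberg--Fujiwara coloring \cite{BBF} at a time. The main new point is Proposition~\ref{necks}: every coarsely connected subset of the kernel has a \emph{neck}, which is either a gap in its projection to a subsurface or a long unbranched piece of its hull in the curve graph. The translates of a neck are the edges of the tree.

\section{Preliminaries}

Sections \ref{hyp} and \ref{chains} collect facts about hyperbolic spaces and projections. Section \ref{systems} lists the properties of $\Mod(S)$ that our quotients will retain, and Section \ref{mcg} verifies them. Section \ref{sc} recalls the small cancellation theorem.

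\subsection{Tubes and tame actions}\label{hyp}
Our $\delta$-hyperbolic spaces are length spaces. When geodesics need not exist, a ``geodesic'' is a path at most $\delta$ longer than the distance between its ends. We write $O(\delta)$ for an absolute multiple of $\delta$, and $\ell(g)$ for stable translation length. An isometry is \emph{loxodromic} if $\ell(g)>0$. We use three standard facts.
\begin{itemize}
\item[(F1)] If $g$ moves $x$ and $y$ at most $\epsilon$, it moves all of $[x,y]$ at most $\epsilon+O(\delta)$. At distance more than $\epsilon+O(\delta)$ from the ends, it acts on $[x,y]$ as a translation by $\pm\ell(g)$, with error $O(\delta)$.
\item[(F2)] Some point is moved at most $m\ell(g)+O(\delta)$ by each of $g,\dots,g^m$.
\item[(F3)] A group with bounded orbits has an orbit of diameter $O(\delta)$.
\end{itemize}

The \emph{hull} of a subset $\Omega$ is the union of the geodesics between its points. A \emph{center} of $\Omega$ is a point within $10\delta$ of all three sides of a triangle, possibly degenerate, with vertices in $\Omega$. A \emph{$w$-tube} of $\Omega$ is a point $q$ of the hull at distance more than $w$ from every center. We always take $w$ large compared with $\delta$. Projection to a geodesic of the hull through $q$ divides $\Omega$ into two nonempty \emph{sides} $\Omega^\pm$. Geodesics from one side to the other pass within $O(\delta)$ of $q$, and
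\begin{equation}\label{cross}
d(x,y)+d(x',y')\ge d(x,x')+d(y,y')+w\qquad(x,x'\in\Omega^-,\ y,y'\in\Omega^+).
\end{equation}

Call an action of a group $A$ on a hyperbolic space \emph{tame} if:
\begin{itemize}
\item[(T1)] there is $\tau>0$ such that every loxodromic has $\ell\ge\tau$;
\item[(T2)] for each $\epsilon$ there is $R(\epsilon)$ such that, when $d(x,y)\ge R(\epsilon)$, the elements moving both $x$ and $y$ at most $\epsilon$ lie in a subgroup which is trivial or generated by one loxodromic.
\end{itemize}

\begin{lmm}\label{acyl}
An acylindrical action of a torsion-free group on a hyperbolic graph is tame.
\end{lmm}
\begin{proof}
Property (T1) is \cite[Lemma 2.2]{Bo}. Let $f,g\ne1$ move two very distant points at most $\epsilon$. By (F1), all the conjugates $g^{-j}fg^j$ with $j$ in any prescribed finite range move a long middle segment at most $\epsilon+O(\delta)$. If $\ell(g)=0$, so do the powers $g^j$. Acylindricity therefore makes $g$ loxodromic and makes $f$ commute with a power of $g$. The stabilizer of the endpoints of $g$ is virtually cyclic and torsion-free, hence cyclic.
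\end{proof}

\begin{lmm}\label{linear}
There is an absolute constant $C_0$ with the following property. Suppose $A$ has no involutions, (T1) holds, and (T2) holds for a single $\epsilon=\kappa\ge C_0\delta$, with constant $R$. Then the stabilizer of the endpoints of any loxodromic is infinite cyclic, and (T2) holds for every $\epsilon\ge\kappa$ with $R(\epsilon)=R+C_0\epsilon$.
\end{lmm}
\begin{proof}
Let $E$ be the group fixing both endpoints of a loxodromic. Its elements with $\ell\le\kappa/2$ move the entire axis at most $\kappa$. So there are finitely many of them, and only the identity has $\ell=0$. Thus $E$ is torsion-free and acts properly and coboundedly on a quasi-line, so $E\cong\Z$. An element exchanging the endpoints would be an involution.

Let $F$ be the set of elements moving $x,y$ at most $\epsilon$, where $d(x,y)\ge R+C_0\epsilon$. Take $x',y'\in[x,y]$ at distance $20\epsilon$ from the ends. By (F1), a commutator $u$ of two elements of $F$ moves $x',y'$ at most $\kappa$, and so do its conjugates by elements of $F$. If $u\ne1$, then $u$ is loxodromic and $F$ preserves its endpoints, which makes $F$ commutative, a contradiction. Non-loxodromic elements of $F$ also move $x',y'$ at most $\kappa$, so they are trivial. The other elements commute, hence share their endpoints.
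\end{proof}

\subsection{Chains of large projections}\label{chains}
Let a group act on a set $\X$ of \emph{points}, and isometrically on a family $\{\C_Y\}_{Y\in\Y}$ of spaces with integer-valued metrics. Suppose we have equivariant nonempty sets $\pi_Y(X)\subset\C_Y$ for $X\in\X\sqcup\Y$ with $X\ne Y$. Put $d_Y(X,Z)=\diam(\pi_Y(X)\cup\pi_Y(Z))$. The \emph{projection axioms} \cite{BBF} require a constant $\theta$ such that $d_Y(X,X)\le\theta$, such that $\min\{d_Y(X,Z),d_Z(X,Y)\}\le\theta$ for distinct $Y,Z\in\Y$, and such that each pair $X,Z$ has $d_Y(X,Z)>\theta$ for only finitely many $Y$.

Regard points as one-point spaces. By \cite[Theorem 4.1, Lemma 4.13]{BBFS}, one may change the projections equivariantly by a bounded amount so that the axioms hold with a constant $\eta=\eta(\theta)$, and moreover
\begin{equation}\label{strong}
d_Y(X,Z)>\eta\quad\Longrightarrow\quad\pi_Z(X)=\pi_Z(Y)\qquad(Y,Z\in\Y).
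\end{equation}
We also admit each $a\in\C_Y$ as an \emph{auxiliary point}, with $\pi_Y(a)=\{a\}$ and $\pi_Z(a)=\pi_Z(Y)$ for $Z\ne Y$. This preserves \eqref{strong}.

Fix $r\ge4\eta$. The \emph{chain} $\Y(X,Z)$ is the set of $Y\ne X,Z$ with $d_Y(X,Z)>r$. It is totally ordered by setting $Y<Y'$ when $d_Y(X,Y')>\eta$ \cite[Proposition 2.3]{BBFS}. In that case $\pi_Y(Y')=\pi_Y(Z)$ and $\pi_{Y'}(Y)=\pi_{Y'}(X)$. The \emph{height} of the pair is $\hgt(X,Z)=\sum_{Y\in\Y(X,Z)}d_Y(X,Z)$.

\begin{lmm}[cf.\ \cite{BBFS}]\label{concat}
\textup{(a)} If $d_Y(X,Z)>\eta$, then $\Y(X,Z)$ consists of $\Y(X,Y)$, then $Y$ if $d_Y(X,Z)>r$, then $\Y(Y,Z)$.

\textup{(b)} For any point $u$, the chain $\Y(X,Z)$ consists of an initial segment of $\Y(X,u)$, at most two other terms, and a terminal segment of $\Y(u,Z)$.

In both cases the projections of the ends to each term of the first and last parts are unchanged. Hence $\hgt(X,Z)\le\hgt(X,u)+\hgt(u,Z)+4r$.
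\end{lmm}
\begin{proof}
In (a), if $d_W(X,Y)>\eta$, then two uses of \eqref{strong} give $\pi_Y(W)=\pi_Y(X)$ and $\pi_W(Z)=\pi_W(Y)$. The case $d_W(Y,Z)>\eta$ is symmetric, and each $W\ne Y$ in $\Y(X,Z)$ falls in one of these cases. In (b), each term $Y$ has $d_Y(X,u)>\eta$ or $d_Y(u,Z)>\eta$. Apply (a) at the last term of the first kind and at the first term of the second kind. At the remaining terms, use the triangle inequality for $d_Y$.
\end{proof}

\subsection{Systems of domains}\label{systems}
Let $G$ be a finitely generated group with word metric $d_G$. A \emph{system} on $G$ starts with a $G$-set of \emph{domains} having finitely many orbits, which are linearly ordered. An initial segment of the orbits is called \emph{annular}. Two distinct domains are either \emph{transverse} or \emph{compatible}, in a $G$-invariant way. Distinct domains in one orbit are transverse, and there are finitely many orbits of compatible pairs. The last orbit is a single non-annular domain $S$, compatible with all others.

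To each domain $U$ we assign, equivariantly, a connected graph $\C_U$, a map $\pi_U$ from $G$ to its vertices, a $\St(U)$-orbit $P_U\subset G$, and a normal subgroup $G_U$ of $\St(U)$. As before, $d_U$ is the diameter of a union of projections. We require the following, for some constant $\theta$.
\begin{itemize}
\item[(A1)] $d_U(x,y)\le\theta\,d_G(x,y)$, and $\pi_U(P_U)$ is $\theta$-dense in $\C_U$.
\item[(A2)] If $U,V$ are transverse, then $\diam\pi_U(P_V)\le\theta$, and every $x\in G$ satisfies $\min\{d_U(x,P_V),d_V(x,P_U)\}\le\theta$.
\item[(A3)] If $U$ is not annular, $\C_U$ is hyperbolic. There is an equivariantly chosen $K_U\lhd\St(U)$ which commutes with $G_U$ and acts trivially on $\C_U$, and the action of $\St(U)/K_U$ is tame. Also $G_S=G$ and $K_S=1$.
\item[(A4)] Let $U$ be non-annular and $Y$ a compatible domain in an earlier orbit. Then $G_Y\le G_U$ or $G_Y\le K_U$. If $x,y\in P_U$ and $d_Y(x,y)>\theta$, then $G_Y$ fixes a vertex on some geodesic from $\pi_U(x)$ to $\pi_U(y)$.
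\item[(A5)] If $U$ is annular, $\pi_U$ identifies $P_U$ with the vertex set of $\C_U$, and $G_U=\langle t_U\rangle$ is central in $\St(U)$. There is a homogeneous quasimorphism $\phi_U$ on $\St(U)$ with $\phi_U(t_U)\ne0$ and $|\phi_U(g)|\le d_U(x,gx)$ for $x\in P_U$.
\item[(A6)] Let $U,Y$ be annular and compatible, and let $g\in G_Y$. Then $gU=U$, and $d_U(x,gx)\le\theta$ for $x\in P_Y$. If $x,y\in P_U$ satisfy $d_U(x,y)\le1$ and $d_Y(x,y)>\theta$, then $d_U(x,gy)\le1$.
\end{itemize}

If $d_Y(x,y)>10\theta$, any edge path from $x$ to $y$ has a vertex whose projection to $\C_Y$ is more than $3\theta$ from those of both ends. By (A2), no vertex serves for two transverse domains. Thus any orbit $\Y$ satisfies
\begin{equation}\label{count}
\#\{Y\in\Y: d_Y(x,y)>10\theta\}\le d_G(x,y)+1.
\end{equation}
So $\Y$ satisfies the projection axioms, with $\X=G$ and $\pi_Y(Z)=\pi_Y(P_Z)$.

\subsection{The system of a mapping class group}\label{mcg}
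Let $\Mod[3]$ be the subgroup fixing the punctures and acting trivially on $H_1(S;\Z/3)$. Its elements are \emph{pure} \cite{Iv1}. In particular, if one of them preserves a multicurve, then it preserves each curve and each complementary piece, and its restriction to a piece is trivial or of infinite order. We need a version of the coloring in \cite{BBF} that introduces no even torsion.

\begin{lmm}\label{color}
There are a finite-index normal subgroup $G\le\Mod[3]$ of $\Mod(S)$ and an odd integer $e_0$ such that:
\begin{itemize}
\item[(a)] for $g\in G$ and any curve $c$, either $gc=c$ or $gc$ crosses $c$;
\item[(b)] if $g\in G$ preserves a multicurve, then $g$ is a product of commuting classes supported on its annuli and its complementary pieces, and the $e_0$-th power of each factor lies in $G$.
\end{itemize}
\end{lmm}
\begin{proof}
In free groups and surface groups, non-conjugate elements remain non-conjugate in some finite $3$-group quotient \cite{Pa}. There are finitely many $\Mod(S)$-orbits of pairs of distinct disjoint curves. So $\pi_1S$ has a characteristic finite $3$-group quotient $Q$ in which no such curves, with either orientation, become conjugate. The kernel $G$ of $\Mod[3]\to\mathrm{Out}(Q)$ satisfies (a). The quotient $\Mod[3]/G$ is a $3$-group, since it acts trivially on the Frattini quotient of $Q$.

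In (b), represent $g$ by a map that is the identity on the boundaries of the annuli, and restrict it to each annulus or piece $W$. The resulting factor acts trivially on the image of $H_1(W;\Z/3)$, and on the quotient of $H_1(S;\Z/3)$ by that image. Its cube thus lies in $\Mod[3]$. Take $e_0=3[\Mod[3]:G]$.
\end{proof}

Our domains are now the essential connected subsurfaces other than pants. We name an annulus by its core curve, and order the $G$-orbits compatibly with complexity. Two domains are transverse if they overlap, meaning that they are neither disjoint nor nested. By Lemma~\ref{color}(a) and purity, distinct domains in one orbit overlap.

Identify $G$ with the orbit of a marking, and write $D_W$ for the usual subsurface projection distance \cite{MM2}. We use two standard results, with a constant $M=M(S)$. Behrstock's inequality \cite{Be} says that $\min\{D_W(x,\partial V),D_V(x,\partial W)\}\le M$ when $V,W$ overlap. The bounded geodesic image theorem \cite{MM2} says that if $W\subsetneq V$, then a geodesic in the curve graph of $V$, all of whose vertices cut $W$, projects to $W$ with diameter at most $M$.

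Choose the orbits $P_U$ equivariantly. The markings in $P_U$ have uniformly bounded intersection with $\partial U$. Let $G_U$ consist of the elements of $G$ supported on $U$. For non-annular $U$, let $\C_U$ be the curve graph of $U$, let $\pi_U$ choose a vertex of the subsurface projection equivariantly, and let $K_U$ be the kernel of $\St(U)\to\Mod(U)$. Here the boundary components of $U$ are treated as punctures.

For annuli the usual arc graph would collapse in our quotients, so we use a larger graph. A \emph{witness} of a curve $c$ is either the annulus $c$ or a domain having $c$ as a boundary curve. Fix a large constant $D$. The graph $\C_c$ has vertex set $P_c$. Join $x$ to $y$ if $d_G(x,y)\le D$. Also join them if $y\in G_Vx$, where $V$ is a non-witness disjoint from $c$ and $x$ is within $D$ of $P_V$. Let $\pi_c\colon G\to P_c$ be an equivariant retraction that changes projections to domains disjoint from $c$, including the annulus, by a uniformly bounded amount. This is the usual projection to a product region \cite{BM}.

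\begin{prp}\label{start}
These data form a system on $G$.
\end{prp}
\begin{proof}
First observe:
\begin{itemize}
\item[($*$)] if $g\in G_V$ and $x$ is within $D$ of $P_V$, then $D_W(x,gx)$ is uniformly bounded unless $W$ is nested in $V$ or is a boundary annulus of $V$.
\end{itemize}
Indeed, if $\partial V$ cuts $W$, both markings project near $\partial V$. If $W$ is disjoint from $V$, then $g$ acts trivially on its curve graph or, for an annulus, fixes a curve crossing it.

By ($*$), $D_W\le Cd_c+C$ for every witness $W$ of $c$, with $C$ uniform. Conversely,
\begin{itemize}
\item[($**$)] $d_c(x,y)$ is bounded in terms of the maximum of $D_W(x,y)$ over the witnesses of $c$.
\end{itemize}
To see this, we may take $x,y\in P_c$. The non-witnesses disjoint from $c$ form a family $\mathfrak U$ closed under nesting. Cone off all parallel copies of the marking graphs of members of $\mathfrak U$. By \cite[Proposition 2.4]{BHS}, the result is hierarchically hyperbolic with the remaining domains as its index set. In particular, its distances are bounded in terms of the largest $D_W$ with $W\notin\mathfrak U$. For $x,y\in P_c$, the terms with $W$ cut by $c$ are bounded. So $x$ and $y$ are joined by boundedly many steps, each of which, up to bounded error, applies an element of some $G_V$, $V\in\mathfrak U$, to a point near $P_V$. These elements preserve $P_c$, so the steps give a path of bounded length in $\C_c$.

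Axiom (A1) now follows from the Lipschitz property of subsurface projections. If $c$ crosses $\partial V$, every witness of $c$ overlaps $V$, and overlaps every witness of $V$ when $V$ is annular. So Behrstock's inequality and ($**$) give (A2). Axiom (A3) follows from hyperbolicity \cite{MM1}, acylindricity \cite{Bo} (elementary for the Farey graph), purity, and Lemma~\ref{acyl}.

In (A4), either $G_Y\le K_U$ and it fixes every vertex, or $Y$ is essential in $U$. In the second case the bounded geodesic image theorem gives a vertex missing $Y$. If $Y$ is annular, apply that theorem to a witness with large projection, which lies in $U$ because $x,y\in P_U$.

For (A5), take a small multiple of the signed translation number on the arc graph of the annulus. Finally, ($*$) and ($**$) show that, for $g\in G_V$ and $x$ near $P_V$, the distance $d_c(x,gx)$ is large only if $G_c\le G_V$. This gives both metric assertions in (A6).
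\end{proof}

\subsection{Small cancellation}\label{sc}
Let $B$ act on a $\delta$-hyperbolic space $X$. The \emph{cylinder} of a loxodromic is a canonical strongly quasiconvex $O(\delta)$-neighborhood of its axis \cite{Co1}. Take a $B$-invariant family of pairs $(H,Y)$, where $Y$ is a cylinder and $H\lhd\St(Y)$. Form $\dot X$ by attaching a hyperbolic cone of radius $\rho$ along each $Y$. In such a cone, points of $Y$ at distance $t$ subtend the angle $\min\{\pi,t/\sinh\rho\}$ at the apex. The inclusion $X\to\dot X$ is $1$-Lipschitz, and points of $X$ at distance $t<2\rho$ in $\dot X$ are at distance at most $\pi\sinh(t/2)$ in $X$. Let $N$ be generated by the groups $H$, and put $\bar X=\dot X/N$.

\begin{thm}[{\cite{DG}, \cite[Section 5]{Co1}, \cite[Theorem A.3]{CS}}]\label{sct}
There are universal constants $\delta_0,\delta_1,\Delta_0,\rho_0>0$ with the following property. Suppose $\delta\le\delta_0$ and $\rho\ge\rho_0$. Suppose the $5\delta$-neighborhoods of distinct members of the family meet in diameter at most $\Delta_0$, and the nontrivial elements of each $H$ move every point of $X$ at least $10\pi\sinh\rho$. Then $\dot X$ and $\bar X$ are $\delta_1$-hyperbolic, and the image of the apex over $Y$ has stabilizer $\St(Y)/H$. If $x\in\dot X$ is at least $\rho/10$ from every apex, then the ball $B(x,\rho/20)$ maps isometrically onto $B(\bar x,\rho/20)$, and nontrivial elements of $N$ move $x$ at least $\rho/5$.
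\end{thm}

\section{The construction}

Section \ref{split} deduces the Main Theorem from the existence of necks. Section \ref{kernel} reduces that existence to two propositions about quotients. After some preparation in Section \ref{reduced}, these are proved in Sections \ref{filling} and \ref{burnside}.

\subsection{Splitting along a neck}\label{split}

\begin{thm}[Main Theorem]\label{main}
There is a positive integer $n=n(S)$ with the following property. If $H<\Mod(S)^n$ is finitely generated and contains a pseudo-Anosov, then $H$ acts on a simplicial tree without a global fixed point, so that every edge stabilizer fixes a curve on $S$. If $H$ is all-pseudo-Anosov, then it is Schottky.
\end{thm}

A \emph{gauge} for a system is an equivariant choice of quasimorphisms $\psi_U$ as in (A5), each with defect at most $1$ and with $|\psi_U(t_U)|\le1$. For annular $U$ put $e_U(x,y)=|\psi_U(g)|$, where $g\in\St(U)$ takes $\pi_U(x)$ to $\pi_U(y)$. For other $U$ put $e_U=d_U$. Thus $e_U\le d_U$ in all cases.

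A set $\Omega\subset G$ has a \emph{$w$-gap} at $U\ne S$ if it can be divided into two nonempty sides, with $e_U(x,y)>w$ whenever $x,y$ lie on opposite sides. A \emph{$w$-neck} is a $w$-gap, or a $w$-tube of $\pi_S(\Omega)$. The set $\Omega$ is \emph{coarsely connected} if its points can be joined to one another by sequences in $\Omega$ with uniformly bounded steps.

\begin{prp}\label{necks}
Let $G$ carry the system of Section \ref{mcg}. For every $w$ there are a gauge and a normal subgroup $\Lambda\lhd G$, with $G/\Lambda$ of finite exponent, such that every coarsely connected subset of a coset of $\Lambda$ with at least two points has a $w$-neck.
\end{prp}

We will apply this to an orbit $Ho$. A careless choice of $o$ could give a neck that merely cuts off $o$. The next lemma prevents this.

\begin{lmm}\label{base}
There is a constant $C$ with the following property. For any gauge and any pseudo-Anosov $g\in G$, there is $o\in G$ such that $\pi_S(o)$ is within $C$ of $[\pi_S(g^{-k}o),\pi_S(g^ko)]$ for large $k$, and such that each $U\ne S$ satisfies
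$\min\{e_U(o,g^{-k}o),e_U(o,g^ko)\}\le C$ for large $k$.
\end{lmm}
\begin{proof}
Let $\lambda^\pm$ be the laminations of $g$. Fix a curve and a marking $x$. For large $k$, the bounded geodesic image theorem shows that $g^{\pm k}x$ and $\lambda^\pm$ have uniformly close projections to all domains disjoint from that curve. So we may use $\lambda^\pm$ in place of $g^{\pm k}o$, at the cost of a uniform error.

Take a simplex $\sigma$ of a tight geodesic from $\lambda^-$ to $\lambda^+$ \cite{Bo}. If $\sigma$ cuts $W\ne S$, tightness implies that the simplices missing $W$ all lie on one side of $\sigma$. Hence $\sigma$ projects to $W$ near $\lambda^-$ or near $\lambda^+$. Complete $\sigma$ to a marking that projects near $\lambda^+$ in the domains missed by $\sigma$, and let $o_1\in G$ be uniformly close to this marking. Then
\begin{equation}\label{corner}
\min\{D_W(o_1,\lambda^-),D_W(o_1,\lambda^+)\}\le C_1\qquad\text{for all }W\ne S.
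\end{equation}

Call a curve $c$ \emph{bad} if $d_c(o_1,\lambda^-)$ and $d_c(o_1,\lambda^+)$ both exceed a large constant $C_2$. Suppose $c$ cuts $W$ and $D_W(o_1,c)$ is large. Then, for one choice of sign, the geodesic from $o_1$ to $\lambda^\pm$ in the curve graph of $W$ stays far from $c$. This follows from \eqref{corner} if $W\ne S$, and from the choice of $\sigma$ if $W=S$. Every witness $V$ of $c$ overlaps $W$ or is properly nested in it, so $D_V(o_1,\lambda^\pm)$ is bounded for that sign. By ($**$), $c$ is not bad.

Thus, for bad $c$, all the distances $D_W(o_1,c)$ are bounded independently of $C_2$. If two bad curves $c,c'$ crossed, both $d_c(\lambda^+,P_{c'})$ and $d_{c'}(\lambda^+,P_c)$ would be large, contrary to (A2). So the bad curves form a multicurve, and applying a multitwist about them to $o_1$ changes $D_W$ by a uniformly bounded amount unless $W$ is a bad annulus. Since $0<|\psi_c(t_c)|\le1$, we can choose $o=\prod t_c^{k_c}\,o_1$ so that $e_c(o,\lambda^+)$ is uniformly bounded for every bad $c$. The bounds for the other domains persist.
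\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{necks} with $w$ large compared with the constants of the system and of Lemma~\ref{base}. Let $n$ be the product of $[\Mod(S):G]$ and the exponent of $G/\Lambda$, so that $\Mod(S)^n\le\Lambda$. Given $H$, choose a pseudo-Anosov $g\in H$, take $o$ from Lemma~\ref{base}, and put $\Omega=Ho$. This set has a $w$-neck.

We use the neck to define a partition of $\Omega$ into two sides, together with a \emph{position} in $\C_S$. For a tube, use its sides and the tube itself. For a gap at $U$, call the classes of the equivalence relation generated by $e_U\le w$ \emph{clusters}. Use one cluster and its complement, positioned at a curve of $\partial U$. Call the $H$-translates of this partition \emph{walls}. They have four properties.
\begin{enumerate}
\item \emph{Any two walls have disjoint sides.} For tubes, four points in the four intersections of sides would contradict \eqref{cross}. Clusters for the same domain are disjoint. Distinct translates $U',U''$ of $U$ are transverse, so by (A2) the set $\Omega$ is the union of one cluster for $U'$ and one for $U''$.
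\item \emph{A wall separating $x$ and $y$ is positioned uniformly near $[\pi_S(x),\pi_S(y)]$.} For gaps this is the bounded geodesic image theorem, applied to $U$ or to a witness.
\item \emph{The number of walls separating $x$ and $y$ is bounded linearly in $d_G(x,y)$.} For gaps use \eqref{count}. For tubes use (2), and the fact that tubes within $w/10$ of each other give the same partition.
\item \emph{A side containing $ho$ contains $hg^ko$ for infinitely many integers $k$.} Translate by $h^{-1}$ and apply Lemma~\ref{base}. For tubes, also use \eqref{cross} with $x=x'=\pi_S(o)$.
\end{enumerate}
By (1) and (3), the walls are the edges of an $H$-tree $T$ \cite{Du}. Each point of $\Omega$ determines a vertex, and the edges between two such vertices are the walls separating the points. By (2), the stabilizer of a wall has a bounded orbit in $\C_S$. It is thus a pure group without pseudo-Anosovs, so it fixes a curve \cite{Iv1}.

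Suppose $H$ fixes a point of $T$. It cannot stabilize a wall, so it fixes a vertex $v$. Take a wall, and a point $ho$ on its side away from $v$. By (4), infinitely many of the elements $g^{-k}h^{-1}$ carry this wall into the finite set of walls between $v$ and $o$. Then a nonzero power of $g$ stabilizes a wall, a contradiction. This proves the first assertion.

Now let $H$ be all-pseudo-Anosov, and induct on its rank. There is one orbit of edges, and edge stabilizers are trivial. So $H$ is a nontrivial free product $H_1*H_2$ of vertex groups, or $H=H_1*\Z$ with $H_1$ a vertex group. By Grushko's theorem and induction, the vertex groups are Schottky or trivial. Hence $H$ is free.

Let $W_1,\dots,W_m$ be the walls from $o$ to $ho$, in order, with equivariantly chosen positions $q_i$. Put $q_0=\pi_S(o)$ and $q_{m+1}=\pi_S(ho)$. For $1\le i<m$, some $x\in\Omega$ lies between $W_i$ and $W_{i+1}$. By (2), the center of the triple $o,x,ho$ in $\C_S$ lies coarsely after $q_i$ and before $q_{i+1}$ along $[q_0,q_{m+1}]$. Therefore
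\[
\sum_{i=0}^m d(q_i,q_{i+1})\le d_S(o,ho)+C(m+1).
\]
The normal form of $h$ has $m+1$ vertex group syllables $a_0,\dots,a_m$. Since the vertex groups are convex cocompact, the word length of $a_i$ is bounded linearly in $d(q_i,q_{i+1})$. Together with (3), this bounds the word length of $h$ in $H$ linearly in $d_G(o,ho)$. So $H$ is undistorted. Finally, a finitely generated undistorted all-pseudo-Anosov subgroup is convex cocompact, by the main theorem of \cite{BBKL}.
\end{proof}

\subsection{Building the kernel}\label{kernel}
The first proposition below removes one orbit from a system, and the second supplies the subgroups that it kills. Bars denote images in a quotient.

\begin{prp}\label{fill}
Let $G$ carry a system whose first orbit is $\Y\ne\{S\}$. There are constants $C,L_0$ with the following property. Let $\Gamma_Y\le G_Y$, for $Y\in\Y$, be an equivariant family of subgroups whose nontrivial elements move every vertex of $\C_Y$ at least $L\ge L_0$. If $\Y$ is not annular, assume that non-loxodromic elements of $\St(Y)/K_Y$ which are congruent modulo $\Gamma_Y$ are conjugate by $\Gamma_Y$. Put $N=\langle\Gamma_Y:Y\in\Y\rangle$ and $N_U=N\cap\St(U)$.

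Then $\bar G=G/N$ carries a system. Its domains are the $N$-orbits $\bar U$ of domains outside $\Y$, its graphs are $\C_{\bar U}=\C_U/N_U$, and its subgroups are the images of $G_U$ and $K_U$. Moreover:
\begin{itemize}
\item[(a)] If $U$ is not annular, $\bar G_U\cap\bar K_U$ is the image of $G_U\cap K_U$, and every element of $\St(\bar U)$ has a lift to $\St(U)$ with the same stable translation length.
\item[(b)] If $\Omega\subset G$ is coarsely connected and has at least two points, one of the following holds.
\begin{itemize}
\item[(1)] For some $Y\in\Y$, the set $\pi_Y(\Omega)$ is covered by the $\Gamma_Y$-translates of two sets of diameter at most $C$, and contains points $a,b$ with $d(a,\gamma b)\le C$ for some $1\ne\gamma\in\Gamma_Y$.
\item[(2)] $\bar\Omega$ has at least two points, and necks lift in the following sense, for any $w\ge10C$. If $\pi_{\bar S}(\bar\Omega)$ has a $w$-tube, then $\pi_S(\Omega)$ has a $(w-C)$-tube. If $\pi_{\bar U}(\bar\Omega)$ is the union of nonempty sets $B^\pm$ at distance at least $w$, then for some lift $U$ the image of $\pi_U(\Omega)$ in $\C_{\bar U}$ lies in the union of the $C$-neighborhoods of $B^-$ and $B^+$, and meets both.
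\end{itemize}
\end{itemize}
\end{prp}

\begin{prp}\label{burn}
Let $B$ act on a hyperbolic graph $X$. Let $K,M$ be commuting normal subgroups such that $K$ acts trivially and the action of $A=B/K$ is tame. Suppose an odd integer $e$ is a multiple of the exponents of $M\cap K$ and $B/MK$, and that every non-loxodromic element of $A$ has order dividing $e$. Then for every $L$ there is a subgroup $\Gamma\le M$, normal in $B$, such that:
\begin{itemize}
\item[(i)] nontrivial elements of $\Gamma$ move every point of $X$ at least $L$;
\item[(ii)] $M/\Gamma$ has finite odd exponent;
\item[(iii)] non-loxodromic elements of $A$ which are congruent modulo $\Gamma$ are conjugate by $\Gamma$;
\item[(iv)] if $B$ is finitely generated and $\Omega$ is a coarsely connected subset of a coset of $\Gamma$ with at least two points, then $\Omega x$ has an $L$-tube for every $x\in X$.
\end{itemize}
\end{prp}

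\begin{proof}[Proof of Proposition~\ref{necks}]
Remove the orbits other than $\{S\}$ one at a time, using Proposition~\ref{fill}. Let $C_j\ge1$ be its constant at step $j$, and put $w_0=w$ and $w_{j+1}=w_j+10C_j$. At each step we arrange that $G_Y/\Gamma_Y$ has finite odd exponent, and that alternative (1) gives a $w_j$-gap.

If $Y$ is annular, scale $\phi_Y$ to have defect at most $1$ and $|\phi_Y(t_Y)|\le1$. Its pullbacks define the gauge on this orbit at the present step and at all earlier ones. Take $\Gamma_Y=\langle t_Y^m\rangle$ with $m$ large and odd. Its nontrivial elements move vertices at least $m|\phi_Y(t_Y)|$. In alternative (1), the values of $\phi_Y$ on $\pi_Y(\Omega)$, measured from a base vertex, lie near two cosets of $m\phi_Y(t_Y)\Z$. Two of these values differ by almost a nonzero element of that group. The errors do not depend on $m$, so for large $m$ there is a $w_j$-gap.

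If $Y$ is not annular, apply Proposition~\ref{burn} to $B=\St(Y)$, $M=G_Y$ and $K=K_Y$ in the current quotient. We check that $e$ exists. By Lemma~\ref{color}(b), $B/MK$ has exponent dividing $e_0$. By Proposition~\ref{fill}(a), an element of $M\cap K$ is the image of a multitwist about $\partial Y$, and a non-loxodromic element of $B$ is the image of a mapping class that preserves $Y$ and is not pseudo-Anosov on it. By Lemma~\ref{color}(b), the $e_0$-th power of either element is a product of commuting elements of groups $G_W$ from earlier orbits, modulo $K$ in the second case. Those groups already have finite odd exponent, as required.

In alternative (1), the set $\pi_Y(\Omega)$ now has diameter at least $L-C$. For $L$ large, a sequence in it with steps at most $L/4$ can visit only one translate of each of the two covering sets. So there is an $L/4$-gap, and we take $L\ge4w_j$.

When only $S$ remains, say at step $k$, the same reasoning lets us apply Proposition~\ref{burn} to the whole group with $L=w_k$. Let $\Lambda$ be the preimage in $G$ of the resulting $\Gamma$. Given $\Omega$, let $\Omega_j$ be its image at step $j$. If $\Omega_j$ has at least two points, then it has a $w_j$-neck. This is Proposition~\ref{burn}(iv) for $j=k$, and follows for smaller $j$ by downward induction from Proposition~\ref{fill}(b).
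\end{proof}

\subsection{Reduced pairs}\label{reduced}
Return to the setting of Section \ref{chains}. Let $\Gamma_Y\le\St(Y)$ be an equivariant family of subgroups whose nontrivial elements move every point of $\C_Y$ at least $L\ge100r$. Let $N$ be the group they generate, and put
\[
\bar d_Y(X,Z)=\min_{\gamma\in\Gamma_Y}d_Y(X,\gamma Z).
\]
A term $Y$ of $\Y(X,Z)$ is a \emph{shortcut} if $\bar d_Y(X,Z)\le r$. In that case $d_Y(X,Z)\ge L-r$. A pair is \emph{reduced} if it has no shortcuts. To \emph{bend} $(X,Z)$ is to replace it by $(X,\gamma Z)$, where $\gamma\in\Gamma_Y$ and $Y\in\Y(X,Z)$.

Part (d) below is a version of the shortening lemmas in \cite{DGO,DHS,CM}. The proof is a peak reduction in the style of Whitehead.

\begin{lmm}\label{ladder}
Let $x$ be a point, possibly auxiliary, and let $y\in\X$.
\begin{itemize}
\item[(a)] At any shortcut, some bend lowers the height. So a point of $Ny$ minimizing $\hgt(x,\cdot)$ forms a reduced pair with $x$.
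\item[(b)] The pair $(x,y)$ can be carried by bends to any reduced pair $(x,y')$ with $y'\in Ny$.
\item[(c)] If $(x,y)$ is reduced with chain $Y_1,\dots,Y_m$, the reduced pairs $(x,y')$ with $y'\in Ny$ are given by $y'=\gamma_1\cdots\gamma_my$, where $\gamma_i\in\Gamma_{Y_i}$. The chain of such a pair is $Y_1,\gamma_1Y_2,\gamma_1\gamma_2Y_3,\dots$.
\item[(d)] If $y\in Nx$ and $y\ne x$, the height is lowered by a bend at some $Y$ with $d_Y(x,y)\ge L/2$.
\end{itemize}
\end{lmm}
\begin{proof}
Write $\hgt(y)=\hgt(x,y)$. A \emph{move} replaces $y$ by $\gamma y$, for any $Y$ and any $1\ne\gamma\in\Gamma_Y$. Since $d_Y(x,y)+d_Y(x,\gamma y)\ge L$, at least one of the two chains contains $Y$. If both do, say that $Y$ \emph{stays}. Then by Lemma~\ref{concat}(a) the height changes by exactly the change in $d_Y$. If only the first chain does, say that $Y$ \emph{drops}. Using an auxiliary point $a\in\pi_Y(x)$ in Lemma~\ref{concat}, we then get
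\[
\hgt(\gamma y)\le\hgt(x,Y)+\hgt(Y,y)+4r\le\hgt(y)-L+5r.
\]
This proves (a). It also shows that a move which does not raise the height is a bend with $d_Y(x,y)\ge L/2$. By Lemma~\ref{concat}(a), bending a reduced pair gives a reduced pair, in which the terms after $Y$ are translated by $\gamma$.

Suppose moves by $\gamma\in\Gamma_Y$ and $\gamma'\in\Gamma_{Y'}$ do not raise $\hgt(y)$, and one of them lowers it. Call this a \emph{peak}. If $Y=Y'$, then $\gamma y$ and $\gamma'y$ are equal or differ by one move. Otherwise assume $Y<Y'$. The point $z=\gamma\gamma'y$ is one move from each of $\gamma y$ and $\gamma'y$, and we claim $\hgt(z)<\hgt(y)$.

If $Y'$ stays, then $\pi_Y(\gamma'y)=\pi_Y(y)$. So $\gamma$ either changes the heights of $y$ and $\gamma'y$ equally, or lowers both, and the claim follows. If $Y$ stays and $Y'$ drops, then $\pi_{\gamma Y'}(x)=\gamma\pi_{Y'}(x)$, so $\gamma Y'$ drops in the move from $\gamma y$ to $z$. If both drop, take $a\in\pi_Y(x)$ and $b\in\pi_{Y'}(y)$. Passing through $a$ and $\gamma\gamma'b$ gives
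\[
\hgt(z)\le\hgt(x,Y)+\hgt(Y,Y')+\hgt(Y',y)+8r<\hgt(y).
\]

Join $y$ to $y'$ by a sequence of moves minimizing the sum of $\hgt+1$ over its points. It has no peaks, so its height strictly falls, then is constant, then strictly rises. The moves in the first two phases are bends. Read backwards from $y'$, those in the third phase are bends of reduced pairs, so their inverses are bends too. This proves (b), and (c) follows. For (d), take $y'=x$. The pair $(x,x)$ admits no bends, so only the first phase occurs.
\end{proof}

\begin{lmm}\label{polygon}
Any cyclic sequence of at most four points of $\X/N$ lifts to a cyclic sequence in $\X$ whose consecutive pairs are reduced.
\end{lmm}
\begin{proof}
Lift it to $x_0,\dots,x_k$ with consecutive pairs reduced, $x_k\in Nx_0$, and $\hgt(x_0,x_k)$ minimal. If $x_k\ne x_0$, take $Y$ and $\gamma$ from Lemma~\ref{ladder}(d). Some $i$ has $d_Y(x_i,x_{i+1})\ge L/8>r$. Applying $\gamma$ to the points after $x_i$ contradicts minimality.
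\end{proof}

For the rest of this subsection fix $\Omega\subset\X$. Assume that any two of its points are joined by a sequence in $\Omega$ whose consecutive pairs have height at most a fixed number $D$. Say $\Omega$ is \emph{sparse at $Y$} if $Y$ is a shortcut of a pair in $\Omega$, and there are $X,X'$ such that every $x\in\Omega$ has $\bar d_Y(x,X)\le2r$ or $\bar d_Y(x,X')\le2r$. Call $Y$ \emph{inner} if it lies in the chain of a reduced pair of points of $N\Omega$.

The next lemma is the source of all our necks. It says that, unless $\Omega$ is sparse somewhere, each of its shortcuts is surrounded by $\Omega$ even in the quotient.

\begin{lmm}\label{inner}
Suppose $\Omega$ is nowhere sparse, and $Y$ is a shortcut of a pair in $\Omega$. Then there are $z_1,z_2,z_3\in N\Omega$ such that all three pairs $(z_i,z_j)$ are reduced and have $Y$ in their chains. Consequently, if $\Omega$ has at least two points, so does its image in $\X/N$.
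\end{lmm}
\begin{proof}
It suffices to show, for any $X,X'$, that some $z\in N\Omega$ has $(Y,z)$ reduced and $\bar d_Y(z,X),\bar d_Y(z,X')>r$. Suppose not.

Put $Y_1=Y$, and choose $x_1\in\Omega$ with $\bar d_Y(x_1,X),\bar d_Y(x_1,X')>2r$. We construct $Y_k$ and $x_k\in\Omega$ inductively, with $(Y_1,Y_k)$ reduced and $\pi_{Y_1}(x_k)=\pi_{Y_1}(x_1)$. The pair $(Y_k,x_k)$ is not reduced, since otherwise Lemma~\ref{concat}(a) would let us take $z=x_k$. Let $Y_{k+1}$ be its first shortcut. As $Y_k$ is a shortcut of a pair in $\Omega$, some $y\in\Omega$ has $d_{Y_k}(y,x_k)>\eta$. Then $Y_{k+1}$ is a shortcut of $(y,x_k)$. Since $\Omega$ is not sparse there, we may choose $x_{k+1}\in\Omega$ with $\bar d_{Y_{k+1}}(Y_k,x_{k+1})>2r$. Lemma~\ref{concat}(a) and \eqref{strong} continue the induction.

Given $x\in\Omega$, choose $z\in Nx$ with $(z,Y_1)$ reduced, using Lemma~\ref{ladder}(a) with an auxiliary base point. By assumption $z$ is within $r$ of $X$ or $X'$ for $\bar d_{Y_1}$, so $\bar d_{Y_1}(z,Y_2)>r$. Hence $(z,Y_k)$ is reduced, and its chain contains $Y_1,\dots,Y_{k-1}$. Take $a\in\pi_{Y_k}(x)$. Some $\Gamma_{Y_k}$-translate of $z$ forms a reduced pair with $a$. By Lemma~\ref{ladder}(a) and (c),
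\[
\hgt(x,Y_k)=\hgt(a,x)\ge(k-1)r\qquad\text{for all }x\in\Omega.
\]

On the other hand, $\pi_{Y_k}$ is not constant on $\Omega$. So there are $x,x'\in\Omega$ with $\hgt(x,x')\le D$ and $\pi_{Y_k}(x)\ne\pi_{Y_k}(x')$. By \eqref{strong}, every $W\in\Y(x,Y_k)$ has $d_W(x',Y_k)\le\eta$. Applying Lemma~\ref{concat}(a) to $(x,x')$ at the last such $W$ gives $\hgt(x,Y_k)\le D+2r$. This is a contradiction for large $k$.

For the last assertion, Lemma~\ref{ladder}(c) shows that distinct points of one $N$-orbit never form a reduced pair. If $\Omega$ lay in one orbit, it would have a shortcut, and $(z_1,z_2)$ would be such a pair.
\end{proof}

Call a pair in $N\Omega$ \emph{admissible} if its shortcuts are inner. If $\Omega$ is nowhere sparse, every pair in $\Omega$ is admissible.

\begin{lmm}\label{extend}
\textup{(a)} If $Y$ is inner and $(X,Y)$ is reduced, then some $z\in N\Omega$ has $(X,z)$ reduced and $d_Y(X,z)>r/2$.

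\textup{(b)} Let $(x,y)$ be admissible, and let $X,Z$ be consecutive in the list consisting of $x$, the shortcuts, and $y$. Then there is a reduced pair $(z,z')$ in $N\Omega$ such that $z=X$ or $d_X(z,z')>r/2$, and $z'=Z$ or $d_Z(z,z')>r/2$.

\textup{(c)} All terms in the chain of an admissible pair are inner, and bends preserve admissibility.
\end{lmm}
\begin{proof}
One end $z$ of a reduced pair through $Y$ has $\bar d_Y(X,z)>r/2$. Translate it by $\Gamma_Y$ to realize this minimum. Lemma~\ref{concat}(a) then gives (a). Applying (a) at $Z$ and then at $X$ gives (b), with $\Y(X,Z)\subset\Y(z,z')$. This proves the first part of (c). After a bend at $Y$, a shortcut other than $Y$ has projection distance at least $L-r$, so it lies in $\Y(x,Y)$ or $\gamma\Y(Y,y)$ and is inner.
\end{proof}

\begin{lmm}\label{tubelift}
Let $\X$ map $N$-equivariantly to a space $E$, where $E$ and $E/N$ are $\delta$-hyperbolic. Suppose reduced pairs have the same distance in $E$ and in $E/N$. Suppose each $Y$ has a point $v_Y\in E$ lying within $\delta$ of $[x,y]$ whenever $d_Y(x,y)>\eta$. There is $C=C(\delta)$ such that, if $\Omega$ is nowhere sparse and its image $\bar\Omega\subset E/N$ has a $w$-tube with $w\ge2C$, then $\Omega$ has a $(w-C)$-tube in $E$.
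\end{lmm}
\begin{proof}
Here ``near'' means within a distance depending only on $\delta$. For $x,y\in\Omega$, the geodesic $[x,y]$ is coarsely covered by the segments joining consecutive members of the list consisting of $x$, the points $v_Y$ of its shortcuts, and $y$. By Lemma~\ref{extend}(b), each segment lies near a geodesic that maps isometrically to the hull of $\bar\Omega$, up to bounded error.

We claim that each center $c$ of $\Omega$ maps near a center of $\bar\Omega$. Fix $C_1\gg\delta$. The claim is clear if $c$ is within $C_1$ of a vertex of its triangle. It follows from Lemma~\ref{inner} if $c$ is within $C_1$ of $v_Y$ for a shortcut $Y$ of one of the sides. Otherwise, the tripod at $c$ with legs of length $C_1/2$ maps near the hull of $\bar\Omega$, changing distances by $O(\delta)$. The image of each tip lies near a geodesic of that hull, and one end of this geodesic lies beyond the tip as seen from $\bar c$. These three ends have a center near $\bar c$.

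Finally, take $x,y\in\Omega$ over opposite sides of the tube $\bar q$. The image of $[x,y]$ runs from one side to the other while staying near the hull, so it passes near $\bar q$. The corresponding point of $[x,y]$ is a $(w-C)$-tube, by the claim.
\end{proof}

\subsection{Removing an orbit}\label{filling}
We prove Proposition~\ref{fill}. Modify the projections to $\Y$ as in Section \ref{chains}. Take $\eta$ large enough that a modified distance above $\eta$ is an original distance above $\theta$. Then choose $r$ large in terms of the system, and $L_0\ge100r$. In this subsection $C$ denotes various constants depending only on the system, and $U\notin\Y$. Write $s_U(x)$ for the image of $\pi_U(x)$ in $\C_U/N_U$.

\step{Step 1. Pairs in $P_U$.}
If $x,y\in P_U$, then by (A2) each term $Y$ of their chain is compatible with $U$, so $\Gamma_Y\le N_U$. Thus bends keep the pair in $P_U$. Lemma~\ref{ladder}(b) has several consequences.
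\begin{itemize}
\item If $(x,y)$ is reduced, $x\in P_U$ and $y\in NP_U$, then $y\in P_U$.
\item $N_U$ is generated by the $\Gamma_Y$ with $Y$ compatible with $U$. To see this, bend $(x,\nu x)$ to $(x,x)$, for $\nu\in N_U$.
\item If $U$ is not annular, bends do not increase $d_U$, by (A4). So a reduced pair in $P_U$ has the same distance in $\C_U$ and in $\C_U/N_U$.
\item If $U$ is annular, (A6) shows that a reduced pair in $P_U$ is adjacent whenever its image is.
\end{itemize}
For non-annular $U$, Lemma~\ref{polygon} now lifts any quadrilateral with vertices in $s_U(P_U)$, preserving the lengths of its sides. The diagonals can only get longer. So the four-point condition descends, and $\C_{\bar U}$ is hyperbolic.

\step{Step 2. Projections.}
Let $P_{\bar U}$ be the image of $P_U$. Call distinct domains of the quotient compatible if they have compatible lifts, and transverse otherwise. Define $\pi_{\bar U}(\bar x)=s_U(x)$, where $p\in P_U$ and $(p,x)$ is reduced. Make these choices equivariantly, taking $p=x$ when $\bar x\in P_{\bar U}$.

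Different choices give answers within $C$ of each other. First fix $p$, and compare $x$ with $\gamma_1\cdots\gamma_mx$ as in Lemma~\ref{ladder}(c). Let $Y_j$ be the first term transverse to $U$; if there is none, the answers agree. Then $\gamma_1\cdots\gamma_{j-1}\in N_U$, while (A2) puts the projections of both $x$ and $\gamma_j\cdots\gamma_mx$ within $\theta$ of $\pi_U(P_{Y_j})$. To compare two base points, lift the triangle $\bar p,\bar p',\bar x$ and use Step 1.

Lifting a triangle $\bar p,\bar x,\bar y$ with $\bar p\in P_{\bar U}$ shows:
\begin{itemize}
\item[($\dagger$)] any $\bar U,\bar x,\bar y$ have lifts such that $(x,y)$ is reduced, and $s_U(x),s_U(y)$ are within $C$ of $\pi_{\bar U}(\bar x),\pi_{\bar U}(\bar y)$. In particular $d_{\bar U}(\bar x,\bar y)\le d_U(x,y)+2C$.
\end{itemize}
A pair with empty chain is the only reduced lift of its image, up to $N$. This applies to adjacent points of $G$, and to $(x,gx)$ when $W$ is annular and outside $\Y$, $x\in P_W$, and $g\in G_W$. So ($\dagger$) gives (A1) and the first metric assertion of (A6).

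If $\bar x,\bar y\in P_{\bar V}$, then the lifts in ($\dagger$) lie in $P_V$ for one lift $V$. If $d_{\bar U}(\bar x,\bar y)$ is large and $\bar U\ne\bar V$, then $U$ and $V$ are therefore compatible. With Step 1, this gives the first half of (A2), the last assertion of (A4), and the last assertion of (A6). For the other half of (A2), lift a triangle $\bar p,\bar q,\bar x$ with $\bar p\in P_{\bar U}$ and $\bar q\in P_{\bar V}$, and apply (A2) upstairs.

It remains to establish the quasimorphism in (A5), tameness, (a), and (b).

\step{Step 3. Straight pairs.}
A \emph{turn} is an ordered triple $(X,Y,Z)$ with $Y\in\Y$, $X,Z\in G\sqcup\Y$, and $\bar d_Y(X,Z)>r$. We claim that if $g(X,Y,Z)=(X,Y,\gamma Z)$ with $g\in G$ and $\gamma\in\Gamma_Y$, then $\gamma=1$.

The elements $g$ and $\gamma^{-1}g$ preserve the bounded sets $\pi_Y(X)$ and $\pi_Y(Z)$. If $Y$ is annular, they commute and $\phi_Y$ vanishes on both, so $\phi_Y(\gamma)=0$ and $\gamma=1$. Otherwise, by hypothesis, $\gamma^{-1}g=\beta g\beta^{-1}$ modulo $K_Y$ for some $\beta\in\Gamma_Y$. Then $g$ preserves $\pi_Y(X)$ and $\beta^{-1}\pi_Y(Z)$. These sets have diameter at most $\eta$ and are more than $r-2\eta\ge R(\eta)$ apart. By (T2), $g\in K_Y$. So $\gamma$ preserves $\pi_Y(Z)$, and again $\gamma=1$.

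By the claim, we can choose a $G$-invariant set of \emph{straight} turns, containing exactly one $(X,Y,\gamma Z)$ for each turn $(X,Y,Z)$. A reduced pair $(x,y)$ determines the sequence $x=Y_0,Y_1,\dots,Y_m,Y_{m+1}=y$, whose middle terms are its chain. Call the pair straight if all consecutive triples in this sequence are straight. In general, let $\gamma_i$ straighten the triple at $Y_i$. Then $(x,\gamma_1\cdots\gamma_my)$ is the unique straight lift of $(\bar x,\bar y)$ starting at $x$. The reverse of a straight pair need not be straight.

\step{Step 4. Quasimorphisms.}
Let $U$ be annular. For $x,y\in P_U$ put $f(x,y)=\phi_U(yx^{-1})$. This function is invariant, antisymmetric, and a cocycle up to bounded error. Let $\vec f(\bar x,\bar y)$ be its value on a straight lift in $P_U$, and put $\bar f(\bar x,\bar y)=\vec f(\bar x,\bar y)-\vec f(\bar y,\bar x)$.

Lift a triangle in $P_{\bar U}$ to $x,y,z\in P_U$ with reduced sides. By Lemma~\ref{concat}(b), after boundedly many turns are discarded, each side consists of two legs, one at each of its vertices, and the two sides at a vertex share that leg. Consider the ordered product of the elements straightening the leg at $x$. Let $\alpha_x$ be the value of $\phi_U$ on this product when the leg is traversed away from $x$, minus its value when the leg is traversed toward $x$. By (A6), $\phi_U$ vanishes on each compatible $\Gamma_Y$, so the discarded turns contribute a bounded error. Up to bounded error, then,
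\[
\bar f(\bar x,\bar y)=2f(x,y)+\alpha_x-\alpha_y.
\]
The sum around the triangle is bounded. So $\bar g\mapsto\bar f(\bar p,\bar g\bar p)$ is a quasimorphism on $\St(\bar U)$.

By Step 1, $\bar f$ is bounded on edges of $\C_{\bar U}$. For $p\in P_U$ the pair $(p,t_U^kp)$ has empty chain, so $\bar f(\bar p,\bar t_U^k\bar p)=2k\phi_U(t_U)$. Homogenizing and rescaling gives (A5).

\step{Step 5. Translation lengths.}
In this step and the next, $U$ is not annular. We identify points of $P_U$ with their projections when discussing $\C_U$.

Nontrivial groups $\Gamma_Y,\Gamma_{Y'}$ with $Y\ne Y'$ cannot commute. If they did, $\Gamma_{Y'}$ would fix some $\gamma Y'\ne Y'$, and would preserve the small set $\pi_{Y'}(\gamma Y')$. By (A3) and (A4), either all the compatible $\Gamma_Y$ lie in $K_U$, or they all lie in $G_U$ and none lies in $K_U$. So $N_U$ lies in $K_U$ or in $G_U$, which gives the first half of (a).

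If $N_U\le K_U$, the action on $\C_U$ is unchanged and there is nothing more to prove. Assume otherwise. By (A4) and (T2), each compatible $\Gamma_Y$ has a nonempty fixed set in $\C_U$ of diameter at most $R(0)$. Choose a vertex $v_Y$ in it. For $x,y\in P_U$,
\begin{equation}\label{locate}
d_Y(x,y)>\eta\quad\Longrightarrow\quad v_Y\text{ is within }C\text{ of }[x,y].
\end{equation}

Given $\bar g\in\St(\bar U)$, choose a lift $g\in\St(U)$ whose stable height $\hgt^\infty(g)=\lim\hgt(x,g^kx)/k$ is within $1$ of the infimum. By Lemma~\ref{concat}, this limit does not depend on the point $x$, and is at most $\hgt(x,gx)+4r$. We show $\ell(\bar g)=\ell(g)$, and may assume $\ell(g)>0$. Fix $p\in P_U$ and let $y=g^mp$. Call $Y$ \emph{sharp} if $d_Y(p,\gamma y)\le2r$ for some $1\ne\gamma\in\Gamma_Y$.

Suppose $Y$ is sharp and $v_Y$ is farther than $d_U(p,gp)+C$ from both $p$ and $y$. By \eqref{locate}, $d_Y(p,g^{\pm1}p)$ and $d_Y(y,g^{\pm1}y)$ are at most $\eta$. It follows that the distinct domains $g^{-1}Y,Y,gY$ all lie in $\Y(p,y)$, with $Y$ between the other two. Thus $d_Y(g^{-1}Y,gY)\ge L-2r$, while $d_Y(g^{-1}Y,\gamma gY)\le2r$ for some $\gamma\in\Gamma_Y$. Concatenating chains along the sequence $g^kY$ gives the first inequality below. An auxiliary point in $\pi_Y(g^{-1}Y)$ gives the second:
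\[
\hgt^\infty(g)\ge\hgt(Y,gY)+L-2r,\qquad \hgt^\infty(\gamma g)\le\hgt(Y,gY)+6r.
\]
This contradicts the choice of $g$.

Hence the list consisting of $p$, the sharp terms, and $y$ has consecutive members $X,Z$ located near $p$ and $y$ respectively, with bounds independent of $m$. There are finitely many orbits of compatible pairs. So if $X\in\Y$, some $x\in P_U$ is within $C$ of $v_X$ and has $d_W(x,X)\le r/2$ for all $W\in\Y\setminus\{X\}$. Its $\Gamma_X$-translates have the same properties. If $X=p$, take $x=p$. Choose $z$ similarly for $Z$, and choose the translates to minimize $\hgt(x,z)$.

Neither $X$ nor $Z$ is then a shortcut of $(x,z)$. Any other shortcut would be a sharp term between $X$ and $Z$. So $(x,z)$ is reduced, and by Step 1 the difference $d_U(p,g^mp)-d_{\bar U}(\bar p,\bar g^m\bar p)$ is bounded independently of $m$. This proves (a), and with it (T1).

\step{Step 6. Property (T2).}
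Fix $\epsilon$, and choose $R_1$ large in terms of $\epsilon$ and the system. Let $F$ be the set of elements of $\St(\bar U)$ that move two points $\bar x,\bar y\in P_{\bar U}$ at most $\epsilon$, where $d=d_{\bar U}(\bar x,\bar y)\ge100R_1$. Let $(x,y)$ be the straight lift, with sequence $Y_0,\dots,Y_{m+1}$. Put $v_0=x$, $v_{m+1}=y$, $v_i=v_{Y_i}$ otherwise, and $l_i=d_U(x,v_i)$. By Step 1 and \eqref{locate}, the numbers $l_i$ are the same, up to $C$, for all reduced lifts of $(\bar x,\bar y)$.

We will find $a<b$ with $l_b-l_a\ge R_1$, such that every $\bar g\in F$ has a lift moving $v_a$ and $v_b$ at most $\epsilon+C$. Lift the quadrilateral $\bar x,\bar y,\bar g\bar y,\bar g\bar x$ to $x',y',y'',x''\in P_U$ with reduced sides. Let $(Y_i')$ and $(Y_i'')$ be the sequences of $(x',y')$ and $(x'',y'')$. These two sides fellow travel at distance $\epsilon+C$.

Suppose first that $l_{a+1}-l_a\ge R_1$ for some $a$, and put $b=a+1$. By Lemma~\ref{ladder}(c), $(Y'_a,Y'_b)$ is an $N_U$-translate of $(Y_a,Y_b)$, and $(Y''_a,Y''_b)$ is its translate by a lift of $\bar g$. This gives the required lift.

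Otherwise let $a_0<a<b<b_0$ be the first indices at which $l_i$ reaches $d/5$, $2d/5$, $3d/5$ and $4d/5$. By \eqref{locate}, the two short sides have projection distance at most $\eta$ in $Y''_{a_0}$ and $Y''_{b_0}$. By \eqref{strong}, the block $Y''_a,\dots,Y''_b$ is then also a block $Y'_{a'},\dots,Y'_{b'}$ of $\Y(x',y')$, with $|l_{a'}-l_a|,|l_{b'}-l_b|\le\epsilon+C$. Straightening its interior turns has a unique result. So the straight blocks $Y_{a'},\dots,Y_{b'}$ and $gY_a,\dots,gY_b$ differ by an element of $N_U$, for any lift $g\in\St(U)$. Again we have the required lift.

By (T2) upstairs, modulo $K_U$ these lifts lie in a group which is trivial or generated by a loxodromic. Suppose one of them, $g$, is nontrivial. By (T1), a bounded power of $g$ has $\ell\gg C$, and by (F1) it translates a long subsegment of $[v_a,v_b]$. That segment maps isometrically to $\C_{\bar U}$, up to error $C$. So $\bar g$ is loxodromic, and hence so is the image of the generator. This proves (T2).

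\step{Step 7. Necks.}
A coarsely connected set satisfies the height assumption of Section \ref{reduced}, because there are finitely many $G$-orbits of steps. If $\Omega$ is sparse somewhere, alternative (1) holds. Assume it is nowhere sparse. Lemma~\ref{inner} shows that $\bar\Omega$ has at least two points, and Lemma~\ref{tubelift} lifts tubes. It remains to treat $\pi_{\bar U}(\bar\Omega)=B^-\cup B^+$.

\emph{Claim. If $(x,y)$ is admissible and $d_U(x,y)>2\theta$, then $s_U(x)$ and $s_U(y)$ lie within a uniform distance $C_1$ of $B^-\cup B^+$.}

Choose $p\in P_U$ minimizing $\hgt(p,x)$. If $(p,x)$ is reduced, use Step 2. Otherwise its first shortcut $Y$ is transverse to $U$, by minimality. Then $d_U(x,P_Y)\le\theta$, so $d_U(y,P_Y)>\theta$, and so $d_Y(y,p)\le\eta$. Hence $Y\in\Y(x,y)$, and $Y$ is inner. Lemma~\ref{extend}(a) gives $z\in N\Omega$ with $(p,z)$ reduced and $d_Y(p,z)>r/2$. Both $x$ and $z$ project to $\C_U$ near $P_Y$, and $s_U(z)$ is near $\pi_{\bar U}(\bar z)$. This proves the claim.

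Take $C_1$ at least as large as the constant in ($\dagger$). Say that a lift $U$ \emph{separates} $(x,y)$ if $s_U(x)$ and $s_U(y)$ are within $C_1$ of $B^-$ and $B^+$ respectively. Choose $x,y\in\Omega$ over $B^-$ and $B^+$. By ($\dagger$) and Lemma~\ref{ladder}(b), a sequence of bends takes $(x,y)$ through admissible pairs to a pair that some lift separates. We show that being separated by some lift passes backwards through a bend.

Suppose $U$ separates $(x,\gamma y)$, where $Y\in\Y(x,y)$ and $\gamma\in\Gamma_Y$, but does not separate $(x,y)$. Then $Y$ is transverse to $U$. We check that $s_U(P_Y)$ is near $B^-$. This is clear if $d_U(x,P_Y)\le3\theta$. Otherwise (A2) gives $d_U(y,P_Y)\le\theta$, and the claim puts $s_U(y)$ near $B^-$. Now $U'=\gamma^{-1}U$ has $d_{U'}(y,P_Y)$ large, so (A2) gives $d_{U'}(x,P_Y)\le\theta$. By the claim, $U'$ separates $(x,y)$.

Thus some lift $U$ separates the original pair. Every point of $\Omega$ is far in $\C_U$ from one member of this pair, so the claim applies to it. This completes the proof of Proposition~\ref{fill}.\qed

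\subsection{Killing loxodromics}\label{burnside}
We prove Proposition~\ref{burn}. The induction is that of \cite{DG,Co1}. We give it in full because we need the additional conclusions (iii) and (iv).

Assume $\delta_1\ge1$. Let $\kappa$ be a large absolute multiple of $\delta_1$, and put $\epsilon_0=\pi\sinh\kappa$. Choose further constants in the order
\[
\epsilon_0\ll\rho\ll R\ll1/\lambda.
\]
Let $X_0$ be $X$ rescaled by a small factor $s\le1/L$. By Lemma~\ref{linear}, we can make $X_0$ $\delta_1$-hyperbolic, with (T2) holding for $\kappa$ and $R$. Choose an integer $m>\epsilon_0/(\lambda\delta_1)$, then $\tau\le\delta_1/m$ satisfying (T1) on $X_0$, and finally a very large odd multiple $n$ of $e$.

We construct successive quotients $B_i$ of $B=B_0$, in which $K$ embeds, and actions of $A_i=B_i/K$ on $\delta_1$-hyperbolic spaces $X_i$, such that:
\begin{itemize}
\item[(I1)] every element of $A_i$ has $\ell\ge\tau$ or has order dividing $ne$;
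\item[(I2)] (T2) holds for $\kappa$, with constant $R$.
\end{itemize}

\step{The inductive step.}
By Lemma~\ref{linear}, each loxodromic of $A_i$ lies in a unique maximal cyclic group $E$, the stabilizer of its cylinder. Call $E$ \emph{short} if its generator has $\ell\le\delta_1$. Intersect its preimage in $B_i$ with the image of $M$. The intersection is isomorphic to $\Z\times(M\cap K)$. Its $n$-th powers form an infinite cyclic group $H_E$, normal in the preimage, whose image in $E$ has index $nd$ with $d\mid e$.

By (I2), the cylinders of distinct short groups overlap in diameter at most $R$. So Theorem~\ref{sct} applies to the rescaled space $\lambda X_i$ and the short groups $H_E$. Let $N_i$ be the group they generate. Put $B_{i+1}=B_i/N_i$ and $X_{i+1}=\dot X/N_i$, where $\dot X$ is the cone-off of $\lambda X_i$. The displacement bound gives $N_i\cap K=1$. The map $X_i\to X_{i+1}$ is $\lambda$-Lipschitz, and apex stabilizers in $A_{i+1}$ have order dividing $ne$.

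An element that moves both ends of a geodesic at most $\epsilon_0$ moves all of it at most $2\epsilon_0$. It fixes any apex within $\rho/2$ of the geodesic, since apices are at least $2\rho$ apart. Away from these balls, the local isometry of Theorem~\ref{sct} lifts the geodesic and the element together, preserving displacements. In particular:
\begin{itemize}
\item[(L)] Let $g\in A_i$ move $x\in\lambda X_i$ at most $\epsilon_0$, and let $\bar g$ move $\bar y$ at most $\epsilon_0$. Then $g$ fixes an apex, or $\bar y$ has a lift $y$, at least $\rho/2$ from all apices, with $d(y,gy)=d(\bar y,\bar g\bar y)$.
\end{itemize}

To prove (I1), suppose $\ell(\bar g)<\tau$ and $\bar g$ fixes no apex. By (F2), the elements $\bar g,\dots,\bar g^m$ move some $\bar y$ at most $\kappa/10$. Lift to $y$ and $g$. By induction and the local isometry, $g,\dots,g^m$ move $y$ at most $\kappa/10$. Since $g$ preserves no cone, $y$ is within $\kappa/10$ of $\lambda X_i$. So $g^m$ moves a point at most $\epsilon_0$ in $\lambda X_i$, and $\ell(g)<\delta_1$ in $X_i$. As $g$ lies in no short group, it is not loxodromic, and its order divides $ne$.

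To prove (I2), let $F$ be the set of elements moving the ends of a geodesic of length at least $R$ by at most $\kappa$. If the geodesic comes within $\rho/2$ of two apices, lift it between two consecutive ones. Each element of $F$ lifts to an element fixing two apices, so $F$ is trivial.

Otherwise a subarc of length at least $R/3$ lifts, with ends $x,y\in\lambda X_i$. The lifts of the elements of $F$ move $x$ and $y$ at most $\epsilon_0$ in $\lambda X_i$. Since $R/4\ge\lambda R+C_0\epsilon_0$, Lemma~\ref{linear} shows that they are all trivial or lie in a single group $E$. Suppose one lift $g$ is nontrivial. Then $x,y$ are near its axis and far apart in $\dot X$, so $E$ is not short. If $\bar g$ had finite order, (F3), (L), and the argument for (I1), applied to all powers, would give $\ell(g)=0$. So $\bar E$ is generated by a loxodromic, proving (I2).

\step{Conclusions (i)--(iii).}
Let $\Gamma\le M$ be the union of the kernels of $B\to B_i$. An element moving a point of $X$ less than $L$ moves a point of each $X_i$ less than $1$. If it is nontrivial, it survives at every step. This is (i).

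Translation lengths shrink by the factor $\lambda$ at each step, so by (I1) the quotient $B/K\Gamma$ has exponent dividing $ne$. Then $M/\Gamma$ has exponent dividing $ne^2$, which is (ii).

For (iii), let finite-order elements $g,g'\in A_i$ have the same image in $A_{i+1}$. By (F3), they move points $x,x'\in\lambda X_i$ at most $1$. If $g=1$, the displacement bound gives $g'=1$. Otherwise $g$ fixes no apex, so by (L) it moves $\beta x'$ at most $1$ in $\dot X$, for some $\beta\in N_i$. The same is true of $\beta g'\beta^{-1}$. These two elements are congruent modulo $N_i$, so they are equal. Downward induction on $i$ proves (iii).

\step{Conclusion (iv).}
Let $\Omega_i$ be the image of $\Omega x$ in $X_i$. The steps connecting $\Omega$ are given by finitely many elements of $\Gamma$, so $\Omega_i$ is a single point for large $i$. We show by downward induction that, if $\Omega_i$ has at least two points, then it has a $w$-tube in $X_i$, where $w$ depends only on $\rho$. Taking $s$ small then gives (iv). In what follows, $C$ denotes constants depending only on $\rho$ and the universal constants.

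Let $\Y$ be the family of short cylinders in $\X=\lambda X_i$, with their metrics rounded up to integers, and let $v_Y$ be the apex over $Y$. If $z$ is a point of $\X$ or another apex, let $\pi_Y(z)$ be the set of points of $Y$ nearest to $z$ in $\dot X$, up to an error of $\delta_1$.

Suppose points of $\pi_Y(z)$ and $\pi_Y(z')$ are more than $3\pi\sinh\rho$ apart. By hyperbolicity, any almost shortest path from $z$ to $z'$ passes near both of the corresponding radial segments, at distance $\rho/4$ from $v_Y$. Its points there still subtend the angle $\pi$, so
\begin{equation}\label{apex}
d_{\dot X}(z,z')=d_{\dot X}(z,v_Y)+d_{\dot X}(v_Y,z').
\end{equation}
This implies the three projection axioms, with $\theta=4\pi\sinh\rho$. Indeed, \eqref{apex} fails for $z=z'$; two apices cannot each lie between the other and a third point; and only finitely many apices lie between two given points. Since $n$ is large, Section \ref{reduced} applies with $\Gamma_Y=H_E$. By \eqref{apex}, bends do not increase distance in $\dot X$. So reduced pairs realize the distance in $X_{i+1}$.

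Geodesics of $\lambda X_i$ lie at Hausdorff distance at most $C$, in $\dot X$, from geodesics of $\dot X$. This is the general fact about coning off uniformly quasiconvex sets in \cite[Section 2]{KR}. Thus hulls and centers in the two spaces correspond. If $\Omega_i$ is nowhere sparse, Lemma~\ref{inner}, the induction hypothesis, and Lemma~\ref{tubelift} give a $(w-C)$-tube in $\dot X$, and hence a $(w-2C)$-tube in $\lambda X_i$. For $w\ge4C$ and $\lambda\le1/2$, this is a $w$-tube in $X_i$.

Suppose instead that $\Omega_i$ is sparse at $Y$. Let $T\ge\lambda n\tau$ be the translation length of the generator of $H_E$. The set $\pi_Y(\Omega_i)$ has diameter at least $T-C$, and lies within $C$ of two $H_E$-orbits in the quasi-line $Y$. It therefore misses an interval of length $T/10$, while having points on both sides of it. The midpoint of this interval is a $w$-tube, provided $\pi_Y$ agrees up to $C$ with nearest-point projection in $\lambda X_i$.

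To check this last point, let $a\in Y$ be nearest to $z$ in $\lambda X_i$. Follow $[z,a]$ until it first comes within a fixed large distance of $v_Y$ in $\dot X$, say at $z'$. The $\dot X$-geodesic from $z$ to $z'$ stays away from $v_Y$, so $d_Y(z,z')\le C$ by \eqref{apex}. Next, $z'$ is joined to $\pi_Y(z')$ by a path of bounded length that avoids the interior of the cone over $Y$. Divide it into boundedly many pieces with ends in $\lambda X_i$, each of which has length at most $1$ or has both ends on another cylinder. Distinct cylinders have bounded overlap, so nearest-point projection to $Y$ changes by at most $C$ along each piece. Hence $a$ is within $C$ of $\pi_Y(z)$.

This proves Proposition~\ref{burn}, and completes the proof of the Main Theorem.\qed

\begin{thebibliography}{BBKL}
\bibitem[Be]{Be} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006).
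\bibitem[BHMS]{BHMS} J. Behrstock, M. Hagen, A. Martin, and A. Sisto, \emph{A combinatorial take on hierarchical hyperbolicity and applications to quotients of mapping class groups}, J. Topol. \textbf{17} (2024).
\bibitem[BHS]{BHS} J. Behrstock, M. Hagen, and A. Sisto, \emph{Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups}, Proc. Lond. Math. Soc. \textbf{114} (2017).
\bibitem[BM]{BM} J. Behrstock and Y. Minsky, \emph{Dimension and rank for mapping class groups}, Ann. of Math. \textbf{167} (2008).
\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg, and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES \textbf{122} (2015).
\bibitem[BBFS]{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara, and A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. \textbf{65} (2019), arXiv:1711.08722.
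\bibitem[BBKL]{BBKL} M. Bestvina, K. Bromberg, A. Kent, and C. Leininger, \emph{Undistorted purely pseudo-Anosov groups}, J. Reine Angew. Math. \textbf{760} (2020).
\bibitem[Bo]{Bo} B. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. \textbf{171} (2008).
\bibitem[CLM]{CLM} M. Clay, C. Leininger, and J. Mangahas, \emph{The geometry of right-angled Artin subgroups of mapping class groups}, Groups Geom. Dyn. \textbf{6} (2012).
\bibitem[CM]{CM} M. Clay and J. Mangahas, \emph{Hyperbolic quotients of projection complexes}, Groups Geom. Dyn. \textbf{16} (2022).
\bibitem[CMM]{CMM} M. Clay, J. Mangahas, and D. Margalit, \emph{Right-angled Artin groups as normal subgroups of mapping class groups}, Compos. Math. \textbf{157} (2021).
\bibitem[Co1]{Co1} R. Coulon, \emph{Partial periodic quotients of groups acting on a hyperbolic space}, Ann. Inst. Fourier \textbf{66} (2016), arXiv:1311.0855.
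\bibitem[Co2]{Co2} R. Coulon, \emph{Infinite periodic groups of even exponents}, arXiv:1810.08372.
\bibitem[CS]{CS} R. Coulon and Z. Sela, \emph{Equations in Burnside groups}, arXiv:2112.07409.
\bibitem[Da]{Da} F. Dahmani, \emph{The normal closure of big Dehn twists and plate spinning with rotating families}, Geom. Topol. \textbf{22} (2018).
\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel, and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017).
\bibitem[DHS]{DHS} F. Dahmani, M. Hagen, and A. Sisto, \emph{Dehn filling Dehn twists}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{151} (2021).
\bibitem[DG]{DG} T. Delzant and M. Gromov, \emph{Courbure m\'esoscopique et th\'eorie de la toute petite simplification}, J. Topol. \textbf{1} (2008).
\bibitem[Du]{Du} M. Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. Lond. Math. Soc. \textbf{38} (1979).
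\bibitem[FM]{FM} B. Farb and L. Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. \textbf{6} (2002).
\bibitem[Fu]{Fu} K. Fujiwara, \emph{Subgroups generated by two pseudo-Anosov elements in a mapping class group. II. Uniform bound on exponents}, Trans. Amer. Math. Soc. \textbf{367} (2015).
\bibitem[Ha]{Ha} U. Hamenst\"adt, \emph{Word hyperbolic extensions of surface groups}, arXiv:math/0505244.
\bibitem[Iv1]{Iv1} N. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. \textbf{115}, Amer. Math. Soc., 1992.
\bibitem[Iv2]{Iv2} N. Ivanov, \emph{Fifteen problems about the mapping class groups}, Proc. Sympos. Pure Math. \textbf{74} (2006).
\bibitem[KR]{KR} I. Kapovich and K. Rafi, \emph{On hyperbolicity of free splitting and free factor complexes}, Groups Geom. Dyn. \textbf{8} (2014).
\bibitem[KL1]{KL1} A. Kent and C. Leininger, \emph{Shadows of mapping class groups: capturing convex cocompactness}, Geom. Funct. Anal. \textbf{18} (2008).
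\bibitem[KL2]{KL2} A. Kent and C. Leininger, \emph{Atoroidal surface bundles}, arXiv:2405.12067.
\bibitem[Ko]{Ko} T. Koberda, \emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups}, Geom. Funct. Anal. \textbf{22} (2012).
\bibitem[KMT]{KMT} T. Koberda, J. Mangahas, and S. Taylor, \emph{The geometry of purely loxodromic subgroups of right-angled Artin groups}, Trans. Amer. Math. Soc. \textbf{369} (2017).
\bibitem[Ma]{Ma} J. Mangahas, \emph{A recipe for short-word pseudo-Anosovs}, Amer. J. Math. \textbf{135} (2013), arXiv:1008.2217.
\bibitem[MT]{MT} J. Mangahas and S. Taylor, \emph{Convex cocompactness in mapping class groups via quasiconvexity in right-angled Artin groups}, Proc. Lond. Math. Soc. \textbf{112} (2016).
\bibitem[MM1]{MM1} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999).
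\bibitem[MM2]{MM2} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000).
\bibitem[Pa]{Pa} L. Paris, \emph{Residual $p$ properties of mapping class groups and surface groups}, Trans. Amer. Math. Soc. \textbf{361} (2009).
\bibitem[Ru]{Ru} I. Runnels, \emph{Effective generation of right-angled Artin groups in mapping class groups}, Geom. Dedicata \textbf{214} (2021).
\end{thebibliography}
\end{document}
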